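\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ball}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ve}{\varepsilon}

\title{A Nearly Polylogarithmic Lower Bound on the Density\\ in the $(7,4)$-Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The regularity lemma and its strong and hypergraph variants are known to require enormous bounds. Much less is known about the extremal problems that motivate these lemmas. A central one is the $(7,4)$-conjecture of Brown, Erd\H{o}s and S\'os, which says that a triple system on $n$ vertices with no four edges on seven vertices has $o(n^2)$ edges. The classical construction for this problem is based on Behrend's sets and has $n^2e^{-O(\sqrt{\log n})}$ edges. We construct such systems with $n^2e^{-(\log\log n)^{1+o(1)}}$ edges. In particular, the conjecture cannot hold with a quasi-polynomial bound.
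\end{abstract}

\section{Introduction}\label{sec:intro}

A proof that relies on Szemer\'edi's regularity lemma usually pays for it with a very poor bound, and this cannot be repaired by improving the lemma. Gowers \cite{Gowers} showed that regular partitions may need a Tower-type number of parts. Kalyanasundaram and Shapira \cite{KS}, and independently Conlon and Fox \cite{CF}, proved that the strong regularity lemma needs Wowzer-type bounds. Moshkovitz and Shapira \cite{MS} then obtained Ackermann-type lower bounds for hypergraph regularity. These theorems describe the limits of a method. Behind them lies the question of how large the bounds must be in the \emph{problems} at which the method is aimed, whatever proof is used. We study this question for one of the oldest such problems.

Let $f(n;v,k)$ be the largest number of edges in a $3$-uniform hypergraph on $n$ vertices in which no $v$ vertices span $k$ edges. The conjecture of Brown, Erd\H{o}s and S\'os \cite{BES} states that $f(n;k+3,k)=o(n^2)$ for every $k\ge3$. Its first case was among the earliest applications of regularity, and is the origin of the triangle removal lemma.

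\begin{theorem}[Ruzsa and Szemer\'edi \cite{RSz}]\label{thm:rs}
We have $n^2e^{-O(\sqrt{\log n})}\le f(n;6,3)=o(n^2)$.
\end{theorem}

The next case, known as the $(7,4)$-conjecture, is open. Solymosi \cite{Sol} used hypergraph removal to prove it for subsets of multiplication tables of groups. Approximate versions of the general conjecture appear in \cite{CGLS}, and versions for systems of large density in \cite{GS,ST}.

The lower bound in Theorem \ref{thm:rs} comes from Behrend's progression-free sets \cite{Behrend}, and the same hypergraphs show that
\begin{equation}\label{eq:behrend}
f(n;7,4)\ge n^2e^{-O(\sqrt{\log n})}\;.
\end{equation}
Bounds of the form $n^{2-o(1)}$ have been extended to other parameters by Ge and Shangguan \cite{GeS} and by Kong, Shangguan and Wang \cite{KSW}. As far as we know, the published improvements of (\ref{eq:behrend}), such as the one that follows from \cite{EHPS}, leave the order $\sqrt{\log n}$ of the exponent unchanged. One might therefore expect the density in the $(7,4)$-problem to be $\exp(-(\log n)^{\Theta(1)})$, as it is in Roth's theorem \cite{KM}. Our main result shows that it is far larger. All logarithms are to base $2$.

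\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all large $n$,
$$
f(n;7,4)\ \ge\ \frac{n^2}{(\log n)^{(\log\log\log n)^C}}\ =\ n^2e^{-(\log\log n)^{1+o(1)}}\;.
$$
\end{theorem}

To compare this with the lower bounds for regularity, suppose that $f(n;7,4)<\eta n^2$ for all $n\ge n_0(\eta)$. From (\ref{eq:behrend}) one gets $n_0(\eta)\ge\exp(\Omega(\log^2(1/\eta)))$. Theorem \ref{thm:main} adds an exponential, and gives
$$
n_0(\eta)\ge\exp\exp\big((\log(1/\eta))^{1-o(1)}\big)\;.
$$
The theorem does not decide the conjecture, and it falls short of a Tower-type bound. It also says nothing about $f(n;6,3)$, since the proof rests on a cancellation between two edges of the forbidden configuration that has no counterpart in a triangle.

Several ingredients come from earlier work. Fixing the values of a few bilinear expressions by the pigeonhole principle is Behrend's idea. Recording information in small shifts of a high-dimensional lattice point is reminiscent of the Ruzsa--Szemer\'edi graphs of Fischer et al.\ \cite{FLNRRS}. One auxiliary claim uses a contracting coupling of the kind used for Kac's walk \cite{Oli,PS}, and another uses lazy sampling in the spirit of Knuth and Yao \cite{KY}. Apart from textbook facts, the proof relies only on a theorem of Kashin and a theorem of Pippenger and Fischer, both stated in Section \ref{sec:prelim}.

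\paragraph{Organization:}
The hypergraph is defined in Section \ref{sec:construct}. Section \ref{sec:overview} explains the ideas behind the definition, states three key lemmas and deduces Theorem \ref{thm:main}. The claims used in the construction are proved in Section \ref{sec:prelim}, and the key lemmas in Sections \ref{sec:first} and \ref{sec:second}.

\section{A Dense Hypergraph for the $(7,4)$-Problem}\label{sec:construct}

This section contains the definitions. Their purpose is explained at the beginning of Section \ref{sec:overview}, which can be read alongside it.

\subsection{A reformulation in terms of squares}

Our hypergraphs are tripartite, with parts indexed by $i\in\{1,2,3\}$, read modulo $3$. For the moment we allow repeated edges.

\begin{definition}[Square]
A \emph{square in direction $i$} is a quadruple of edges, not necessarily distinct, of the form
$$
e=(z,x,y),\qquad e'=(z,x',y'),\qquad p=(z_1,x,y'),\qquad p'=(z_2,x',y),
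$$
where the vertices are listed in the order of the parts $i,i+1,i+2$. The square is \emph{trivial} if $e$ and $e'$ are the same edge.
\end{definition}

\begin{claim}\label{clm:squares}
If all squares in all three directions are trivial, then there are no repeated edges, and no seven vertices span four edges.
\end{claim}

Fix a square, and let $F$ be a function on the edges. We call $F$ \emph{left} if $F(p)=F(e)$ and $F(p')=F(e')$, and \emph{right} if $F(p)=F(e')$ and $F(p')=F(e)$. Every function of the vertex in part $i+1$ is left, and every function of the vertex in part $i+2$ is right. For vector-valued $F$ put $\Delta F=F(e)-F(e')$. If $F$ is left and $F'$ is right, then $T=\ip{F}{F'}$ satisfies
\begin{equation}\label{eq:mixed}
T(e)+T(e')-T(p)-T(p')=\ip{\Delta F}{\Delta F'}\;.
\end{equation}

\subsection{Programs and parameters}

Throughout, $r$ is a large power of $2$, and
$$
\ell=\log r,\qquad \lambda=\lceil\log\ell\rceil,\qquad \tau=r^{-3}\;.
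$$
Norms and inner products are Euclidean, also for matrices, and $\ball$ is the unit ball of $\R^r$. We write $a=O^*(b)$ if $|a|\le r^{C}b$ for an absolute constant $C$.

\begin{definition}[Program]
Let $u$ and $v$ range over two finite sets. A \emph{program} is a sequence of $\{0,1\}$-valued functions $g_1(u,v),\dots,g_q(u,v)$, called \emph{gates}. Each gate is either a \emph{comparison} $\mathbf 1[a(u)\ge b(v)]$ with $a,b$ integer-valued, or the NAND of two earlier gates. A vector-valued function $F$ has \emph{cost} at most $q$ if for some such program
\begin{equation}\label{eq:cost}
F(u,v)=F_1(u)+F_2(v)+\sum_{h=1}^q c_hg_h(u,v)\;,
\end{equation}
where the $c_h$ are fixed vectors. The \emph{height} of this representation is the largest norm of $F_1$, of the vectors $c_h$ and of the functions $a$ in the comparisons.
\end{definition}

We will need two objects, whose existence is proved in Section \ref{sec:prelim}.

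\begin{claim}\label{clm:gauss}
There is an absolute integer $C_0\geq 1$ with the following property. For $\sqrt r\le k\le r^2$ and $0<s<1$ there are a product $\Omega$ of at most $\lambda^{C_0}k$ cyclic groups, each of order at most $2r^2/s$, and a map $G:\Omega\to\R^k$ with $|G|\le r^2$, such that:
\begin{enumerate}
\item A uniform $\omega\in\Omega$ can be coupled with a standard Gaussian $\xi\in\R^k$ so that $|G(\omega)-\xi|\le s$ with probability at least $0.9$.
\item The function $G(u+v)$ has cost at most $\lambda^{C_0}k$, with height $O^*(1/s)$.
\end{enumerate}
\end{claim}

\begin{claim}\label{clm:tubes}
Let $M=\lfloor\tau^{-r}r^{-22}\rfloor$. There are orthogonal $r\times r$ matrices $S_1,\dots,S_M$ such that:
\begin{enumerate}
\item $S_\mu+S_\mu^T=(2/r)I$ for every $\mu$.
\item Each $S_\mu$ is a product of $2\ell+1$ orthogonal matrices, each of which is block diagonal, with blocks of size at most $2\ell^3$, in some ordering of the coordinates.
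\item For uniform $(\mu,x,t)\in[M]\times\ball\times\tau\ball$, with probability at least $1/2$ the point $y=S_\mu x+t$ satisfies
\begin{equation}\label{eq:sep}
|y-S_{\mu'}x|>(1+1/r)\tau\qquad\mbox{for all }\mu'\ne\mu\;.
\end{equation}
\end{enumerate}
\end{claim}

We now set
$$
B=200\lambda^{C_0},\qquad \kappa=r^{-10},\qquad \ve=r^{-100},\qquad s=\ve^{2B},\qquad\delta=\ve^{3B}\;.
$$
Since $B\to\infty$, each of $\ve^B,s,\delta,s^2$ exceeds the next one by more than any fixed power of $r$. Also, $\log(1/\delta)=300B\ell\le\ell^2$.

\begin{claim}\label{clm:apply}
There is an absolute integer $C_1\geq 1$ such that the following holds with $K=r\ell^{C_1}$. Suppose $u$ determines $\mu\in[M]$ and $t\in2\ball$, and $v$ determines $w\in2\ball$. Then each of $S_\mu w+t$ and $S_\mu^T(w-t)$ is within $O^*(\delta)$ of a function of cost at most $K$ and height $O^*(1)$.
\end{claim}

Put $m_j=2^j\lfloor r/B^2\rfloor$, and let $J$ be the least integer with $B^2m_J\ge200K$. Then $J=O(\lambda)$ and $B^2m_J\le400K\le r^2$.

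\subsection{Carriers}\label{subsec:carriers}

\begin{definition}[Carrier]
A \emph{carrier} of dimension $d$ and order $\nu$ consists of the following data:
\begin{itemize}
\item probability spaces $W_1,W_2,W_3$, in which each point has one of finitely many \emph{labels};
\item a finite set of \emph{patches}, and for each patch $\pi$ partially defined \emph{coordinates} $a_i^\pi:W_i\to\Z^d$;
\item a finite set of at least $\nu^2r^{-O(1)}$ \emph{sites} $(\pi,b_1,b_2,b_3)$, where $b_i\in\Z^d$ and $b_1+b_2+b_3=0$.
\end{itemize}
A site and a vector $\gamma\in\{0,1\}^d$ define the \emph{box}
$$
\{a_1^\pi=b_1\}\times\{a_2^\pi=b_2\}\times\{a_3^\pi=b_3+\gamma\}\subseteq W_1\times W_2\times W_3\;.
$$
We require that every side of every box has measure at least $1/\nu$, and that all triples in the $2^d$ boxes of a given site have the same three labels.
\end{definition}

A \emph{grid of side $\sigma$} is a translate of the standard partition of a Euclidean space into cubes of side $\sigma$. A point is \emph{deep} in the grid if its distance from every wall is at least $r^{-5}\sigma$. In dimension at most $r^2$, a fixed point is deep in a random translate with probability at least $1-2r^{-3}$. Integer parts of vectors are taken entrywise.

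\paragraph{The ball carriers $\cS_1,\cS_2,\cS_3$.}
The carrier $\cS_i$ has dimension $r$ and order $\nu=\mathrm{vol}(\ball)/\delta^r$. Its spaces are $W_i=[M]\times\tau\ball$ and $W_{i+1}=W_{i+2}=\ball$, with uniform measures. We write their points as $(\mu,t)$, $x$ and $y$. Labels record the cubes of a grid of side $s$ containing $t$, $x$ and $y$, and the label of $(\mu,t)$ also records $\mu$.

Call a triple \emph{good} if $y=S_\mu x+t$, condition (\ref{eq:sep}) holds, $|x|\le1-2\tau$, $|t|\le\tau-s$, and $t,x,y$ are deep. By Claim \ref{clm:tubes} and averaging, we can fix the grid so that a uniform $(\mu,x,t)$ gives a good triple with probability at least $1/4$.

The patches are the indices $\mu\in[M]$, with coordinates
$$
a_i^\mu(\mu,t)=\lfloor t/\delta\rfloor,\qquad a_{i+1}^\mu(x)=\lfloor S_\mu x/\delta\rfloor,\qquad a_{i+2}^\mu(y)=\lfloor -y/\delta\rfloor\;.
$$
The first of these is defined only on points with index $\mu$. Each good triple gives a site, in which $b_i$ and $b_{i+1}$ are its coordinates and $b_{i+2}=-b_i-b_{i+1}$. For each site we fix one good triple that gives it, and call it the \emph{anchor} of the site.

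A given site arises with probability at most $1/(M\tau^r\nu^2)$, so there are at least $M\tau^r\nu^2/4\ge\nu^2r^{-23}$ sites. The sides of its boxes are cubes of side $\delta$ lying within $O^*(\delta)$ of the anchor. Hence they are contained in the relevant balls, carry the labels of the anchor, and have measure at least $1/\nu$.

\paragraph{The rotation carriers $\cR_1,\dots,\cR_J$.}
All three spaces of $\cR_j$ are the group $\Gamma=SO(B)^{m_j}\subseteq\R^{B^2m_j}$ with Haar measure. Products and transposes are taken block by block. The dimension of the carrier is $d=\dim\Gamma=m_jB(B-1)/2$. The label of a point records its cubes in two grids, of sides $\kappa$ and $s$.

A triple $(w_1,w_2,w_3)$ is \emph{good} if $w_1w_2w_3=I$ and each $w_i$ is deep in both grids. We fix the grids so that a random pair $(w_1,w_2)$ gives a good triple with probability at least $1/2$. A patch is the triple of labels of a good triple. For each patch $\pi$ fix a good triple $(h_1,h_2,h_3)$ with these labels, and for $w_i$ with the same label as $h_i$ define small skew-symmetric $A_i=O^*(s)$ by
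$$
e^{A_1}=w_1h_1^{-1},\qquad e^{A_2}=h_1w_2h_3,\qquad e^{A_3}=h_3^{-1}w_3\;.
$$
Identify the Lie algebra with $\R^d$ through an orthonormal basis, and set $a_i^\pi(w_i)=\lfloor A_i/\delta\rfloor$. Each good triple gives a site, in which $b_1$ and $b_2$ are its coordinates and $b_3=-b_1-b_2$. Again we fix an anchor for each site.

We have $e^{A_1}e^{A_2}e^{A_3}=w_1w_2w_3$, so a good triple satisfies $A_1+A_2+A_3=O^*(s^2)$, which is less than $\delta$. Thus each side of a box is the image of a full cube of side $\delta$, lies within $O^*(\delta)$ of the anchor, and carries its label. The Jacobian of the exponential map at $A_i$ is $1+O^*(s)$. So if we define the order as $\nu=2\,\mathrm{vol}(\Gamma)/\delta^d$, using Riemannian volume, then the sides have measure between $1/\nu$ and $4/\nu$. It follows that there are at least $\nu^2/32$ sites. Note also that $\mathrm{vol}(\Gamma)\le e^{O(d)}$.

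We record what both constructions have in common.

\begin{fact}\label{fact:anchor}
Every triple in a box is within $O^*(\delta)$ of the anchor of its site. Moving the points of an anchor by $O^*(\delta)$ does not change their labels.
\end{fact}

\subsection{Adding fibres to the carriers}\label{subsec:fibres}

For $1\le j\le J$ let $\Omega_j$ and $G_j$ be given by Claim \ref{clm:gauss} with $k=Bm_j$. For each direction $i$ we attach to $\cR_j$ a \emph{fibre} $(i,j)$, which is one more copy of $\Omega_j$ in each of the three parts. We denote its entries in parts $i,i+1,i+2$ by $v,u,w$, and the points of $\cR_j$ in these parts by $z,x,y$.

The group $SO(B)^{m_j}$ acts block by block on $\R^{Bm_j}$. For $1\le k\le B$, let $x_k\in\R^{Bm_j}$ consist of the $k$th columns of the blocks of $x$, and let $y_k$ consist of the $k$th columns of the blocks of $y^T$. Let $\bar x,\bar y$ be the centres of the $\kappa$-cubes containing $x,y$, and define $\bar x_k,\bar y_k$ from them in the same way. Fix one group element with each label, and let $\tilde z$ be the one with the label of $z$. The vector
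\begin{equation}\label{eq:P}
P=\sum_{k=1}^B\ve^k\big(\bar x_k+\tilde z^T\bar y_k\big)
\end{equation}
and the element $\tilde z$ depend only on the patch $\pi$, and $|P|=O(\ve r)$.

\begin{claim}\label{clm:perm}
For every patch $\pi$ there is a permutation $\Psi_\pi$ of $\Omega_j$ such that at least half of all $\omega\in\Omega_j$ satisfy $|G_j(\Psi_\pi(\omega))-\tilde z^TG_j(\omega)-P|\le2s$.
\end{claim}

We call $(v,u,w)$ \emph{admissible} for $\pi$ if $w=\Psi_\pi(u+v)$ and
\begin{equation}\label{eq:adm}
|G_j(w)-\tilde z^TG_j(u+v)-P|\le2s\;.
\end{equation}
There are at least $|\Omega_j|^2/2$ admissible triples.

To adjust the number of vertices we add a \emph{padding fibre}. Its group $\Omega_0$ is a product of $K$ cyclic groups, each of order at most $\delta^{-\lambda}$, so we may take $|\Omega_0|$ to be any power of $2$ up to $\delta^{-\lambda K}$. Its entries in parts $1,2,3$ are $v,u,w$, its permutation $\Psi_\pi$ is the identity, and all triples with $w=u+v$ are admissible.

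In every fibre we call $v$, $u$ and $-\Psi_\pi^{-1}(w)$ the \emph{normalized entries} in the corresponding parts. Their sum is zero. We regard each of them as an integer vector, by taking least non-negative residues.

\subsection{Tasks, and the hypergraph $H$}\label{subsec:H}

A \emph{configuration} is a choice of a site in each of the $J+3$ carriers and of an admissible triple in each of the $3J+1$ fibres. It determines all labels, since sites do. It remains to choose the vectors $\gamma$. For each direction $i$ we list some functions of the form (\ref{eq:cost}), called \emph{tasks}, whose inputs $u,v$ are determined by the labels and the fibre entries.

\begin{itemize}
\item The \emph{Gaussian task} $(i,j)$ is the function $G_j(u+v)$ of the fibre $(i,j)$. Its cost is at most $\lambda^{C_0}Bm_j=B^2m_j/200$.
\item For each $i'\ne i$ there is a \emph{ball task}. Its inputs $u$ and $v$ are the labels of $\cS_{i'}$ in parts $i'$ and $i$, respectively. It approximates the point of $\cS_{i'}$ in the remaining part to within $O^*(s)$. Claim \ref{clm:apply}, applied to the centres of the cubes, provides such a function of cost at most $K$.
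\item For each fibre there is an \emph{addition task}. Its inputs $u$ and $v$ are the normalized entries in parts $i+1$ and $i$, and its value is the normalized entry in part $i+2$. In a factor $\Z_N$ this value is
$N\cdot\mathbf 1[u\ge1-v]+N\cdot\mathbf 1[u\ge N+1-v]-u-v$,
so the cost is two gates per factor.
\end{itemize}

We \emph{store} a task in a carrier by giving each of its gates a separate coordinate of the carrier. The Gaussian task $(i,1)$ has cost at most $r$, and is stored in $\cS_i$. The coordinates of each $\cR_j$ are divided among the three directions, so that each direction gets at least $B^2m_j/10$ of them. For $j<J$, the Gaussian task $(i,j+1)$ is stored in $\cR_j$. The ball and addition tasks of direction $i$ are stored in $\cR_J$. They fit, since their total cost is at most
$$
2K+2K+6\sum_{j\le J}B^2m_j/200\le0.08\,B^2m_J\;.
$$

Given a configuration, let $\gamma$ in each carrier list the values of the gates stored there, with zeros in unused coordinates. This selects one box in every carrier. Note that \emph{the vectors $\gamma$ depend only on the labels and the fibre entries}.

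Let $V_i$ be the product of the spaces $W_i$ of all carriers and of the groups of all fibres. Let $\nu_*$ be the product of the orders of all these carriers and groups. Each configuration defines a product box in $V_1\times V_2\times V_3$ whose sides have measure at least $1/\nu_*$, and there are at least $\nu_*^2r^{-O(J)}$ configurations.

Sample $\lceil\nu_*\rceil$ independent points from each $V_i$, to serve as the vertices of part $i$. For each configuration whose box has a sampled point in all three sides, select one such triple as an edge. This happens with probability at least $(1-1/e)^3>1/4$, so we can fix a sample that gives at least $\nu_*^2r^{-O(J)}$ edges. Every edge remembers its configuration. In particular, in each carrier it has a patch $\pi$ and coordinates $a_i=a_i^\pi$, and
\begin{equation}\label{eq:sum}
a_1+a_2+a_3=\gamma\;.
\end{equation}

Finally we thin out the edges. In the proofs below we name certain functions $\ip{F}{F'}$ on the edges and call them \emph{tests}. Their definitions do not depend on any square. In each direction we use at most two tests for each carrier and each task, and $B+1$ further tests for each rotation carrier. So there are $O(JB)$ tests. All coordinates are $O^*(1/\delta)$ and all tasks have height at most $\delta^{-2\lambda}$, so every test will be bounded by $\delta^{-6\lambda}$. Divide the range of each test into intervals of length $\delta^2$, classify the edges by the intervals containing their test values, and let $H$ be the largest class. Then
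\begin{equation}\label{eq:count}
e(H)\ge\nu_*^2\,r^{-O(J)}\delta^{O(\lambda JB)}\ge\nu_*^2\,r^{-\lambda^{O(1)}}\;,
\end{equation}
and (\ref{eq:mixed}) gives the following.

\begin{fact}\label{fact:test}
Let $\ip{F}{F'}$ be a test. If, on some square of $H$, one of $F,F'$ is left and the other is right, then $|\ip{\Delta F}{\Delta F'}|\le2\delta^2$.
\end{fact}

\section{Proof Overview, Key Lemmas and Proof of Theorem \ref{thm:main}}\label{sec:overview}

The edges through a vertex $z$ match vertices $x$ with vertices $y$. We want tests for which $\ip{\Delta F}{\Delta F'}$ is positive on any two distinct edges of such a matching. For a translation $y=x+z$ in $\Z^d$ the test $\ip xy$ does this, as in Behrend's construction. However, translations move a convex body off itself, and this costs a factor exponential in $d$. That loss is the reason for the square root in (\ref{eq:behrend}).

A rotation preserves the ball, so it has no such cost. If $S+S^T=(2/r)I$, then $\ip{\Delta x}{S\Delta x}=|\Delta x|^2/r$ is still positive, while $x$ and $Sx$ are almost orthogonal, like two independent points. The skew-symmetric part of $S$ contributes opposite amounts to $p$ and $p'$, and they cancel. This is the ball carrier. It handles $r$ dimensions, but only in one of the three directions.

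To deal with the other directions we let the carriers help each other. Once the four edges of a square are known to lie in one patch, each lattice coordinate can carry one gate of a computation. This allows us to treat the output of the computation, which depends on $z$, as a function of $x$ alone. So $\cS_i$ supplies $r$ gates in direction $i$. Unfortunately, the other two ball carriers need $r(\log r)^{O(1)}$ gates.

The rotation carriers close this gap. A matrix in $SO(B)$ has about $B^2/2$ degrees of freedom, but it acts on a space of dimension $B$. One Gaussian vector of dimension $B$ can be used $B$ times, once for each column. As a result, $\cR_j$ supplies more gates than it consumes, and $O(\log\log r)$ doublings are enough.

We now make this precise. Fix a square $(e,e',p,p')$ of $H$ in direction $i$. We say that a carrier is \emph{locked} if the four edges have the same patch in it. In a locked carrier $a_{i+1}$ is left, $a_{i+2}$ is right, and $\Delta a_i=0$.

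\begin{lemma}\label{lem:convert}
Suppose that a carrier is locked. Then:
\begin{enumerate}
\item The vectors $\Delta a_{i+1}$ and $\Delta a_{i+2}$ have disjoint supports, and their sum is $\Delta\gamma$.
\item Let $F$ be a task of direction $i$ stored in the carrier, written as in (\ref{eq:cost}). Suppose that $v(e)=v(e')$ and that $u$ is left. Let $\alpha_h$ be the entry of $a_{i+1}$ assigned to the gate $g_h$. Then
$$
\tilde F=F_1(u)+\sum_hc_h\alpha_h
$$
is left, and $\Delta\tilde F=\Delta F$. The same holds with ``right'' and $a_{i+2}$ in place of ``left'' and $a_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:ball}
The carrier $\cS_i$ is locked. If $\cR_J$ is locked, then so are the other two ball carriers.
\end{lemma}

\begin{lemma}\label{lem:rot}
If the carrier that stores the Gaussian task $(i,j)$ is locked, then so is $\cR_j$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
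We first show that our square is trivial. By Lemma \ref{lem:ball}, $\cS_i$ is locked. Lemma \ref{lem:rot} then locks $\cR_1,\dots,\cR_J$ in turn, and Lemma \ref{lem:ball} locks the two remaining carriers.

The edges $e$ and $e'$ have the same labels. In a rotation carrier this is part of being locked. In a ball carrier, Lemma \ref{lem:convert}(1) shows that their coordinates differ by at most $1$ in each entry, so Fact \ref{fact:anchor} applies.

Consider any fibre. All four edges use the same permutation $\Psi_\pi$ in it. Hence the normalized entry in part $i+1$ is left, the one in part $i+2$ is right, and the one in part $i$ is the same for $e$ and $e'$. Let $F$ be the normalized entry in part $i+2$, which is the value of an addition task. By Lemma \ref{lem:convert}(2) and the test $\ip{\tilde F}{F}$ we get $|\Delta F|^2\le2\delta^2$, so $\Delta F=0$. The normalized entries sum to zero, and therefore $e$ and $e'$ agree in the whole fibre.

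Since $e$ and $e'$ have the same labels and the same fibre entries, $\Delta\gamma=0$ in every carrier. Lemma \ref{lem:convert}(1) now gives $\Delta a_{i+1}=\Delta a_{i+2}=0$, so they have the same sites. They come from the same configuration, and thus $e=e'$. By Claim \ref{clm:squares}, $H$ has no repeated edges and no four edges on seven vertices.

It remains to choose the size. Given a large $n$, let $r$ be the least power of $2$ with $\lambda K\log(1/\delta)\ge\log n$. The left-hand side grows by a bounded factor when $r$ doubles, so it is $\Theta(\log n)$. In particular $r\le\log n$. The carriers have total dimension $O(K)$, and the groups $\Omega_j$ with $j\ge1$ have $O(K)$ factors in total. So without the padding fibre,
$$
\log\nu_*=O(K\log(1/\delta))=O(\lambda^{-1}\log n)\;.
$$
We can therefore choose $|\Omega_0|$ so that $n/8<\nu_*\le n/4$. Then $H$ has at most $n$ vertices, and by (\ref{eq:count}) it has at least $n^2(\log n)^{-(\log\log\log n)^{O(1)}}$ edges.
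\end{proof}

\section{Some Preliminary Claims}\label{sec:prelim}

Here we prove the claims of Section \ref{sec:construct}. We use the following two results.

\begin{theorem}[Kashin \cite{Kashin}]\label{thm:kashin}
There is $c>0$ such that for every $D$ some linear isometry $E:\R^D\to\R^{2D}$ satisfies $\|E\theta\|_1\ge c\sqrt D\,|\theta|$ for all $\theta$.
\end{theorem}

\begin{theorem}[Pippenger and Fischer \cite{PF}]\label{thm:pf}
If a fixed multitape Turing machine takes at most $T$ steps on all inputs of a given length, which is at most $T$, then its output on these inputs is computed by a Boolean circuit of size $O(T\log T)$.
\end{theorem}

Any bit that depends only on $u$, or only on $v$, is a comparison. So a circuit of size $q$ whose inputs are such bits gives a program with $O(q)$ gates, and a vector that it outputs in binary has cost $O(q)$. We also use that a multitape machine can merge-sort $L$ records of $b$ bits in time $O(Lb\log L)$.

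\begin{proof}[Proof of Claim \ref{clm:squares}]
If two edges $e,e'$ share their vertices in parts $i$ and $i+1$, then $(e,e',e',e)$ is a square, so $e=e'$. Thus distinct edges share at most one vertex. Suppose that four edges cover $n_1\le n_2\le n_3$ vertices in the three parts, with $n_1+n_2+n_3\le7$. Then $n_1n_2\ge4$, which forces $n_1=n_2=2$ and $n_3\le3$. So the edges contain the four pairs between two sets $\{x,x'\}$ and $\{y,y'\}$, and two of them have the same third vertex. These two share no other vertex, so the four edges form a non-trivial square.
\end{proof}

\begin{proof}[Proof of Claim \ref{clm:apply}]
Round $t$, $w$ and the entries of the $2\ell+1$ factors of $S_\mu$ to $\ell^2$ binary places. These numbers, together with the orderings of the coordinates, are described by $r\ell^{O(1)}$ bits, each depending only on $u$ or only on $v$. A machine applies a factor, or its transpose, by sorting the coordinates, multiplying block by block, rounding and sorting back. The total time is $r\ell^{O(1)}$. Since the factors are orthogonal, the accumulated error is $O^*(2^{-\ell^2})=O^*(\delta)$. Now apply Theorem \ref{thm:pf}.
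\end{proof}

\begin{proof}[Proof of Claim \ref{clm:perm}]
If $\xi$ is a standard Gaussian, then $\tilde z^T\xi+P$ is within total variation distance $|P|=o(1)$ of a standard Gaussian. Using Claim \ref{clm:gauss}(1) twice, we can couple two uniform elements $\omega,\omega'\in\Omega_j$ so that $|G_j(\omega')-\tilde z^TG_j(\omega)-P|\le2s$ with probability at least $0.8-o(1)$. By Birkhoff's theorem this coupling is an average of permutations, and one of them is as required.
\end{proof}

\begin{proof}[Proof of Claim \ref{clm:gauss}]
We first approximate a Gaussian vector by a linear image of independent variables with step-function densities. Then we show how to sample these variables cheaply.

\smallskip\noindent\emph{Step 1: a step function.}
Put $h=\ell^{-10}$, let $\phi$ be the standard Gaussian density on $\R$, and define
$$
\psi(t)=h\sum_{a\in\Z:\ (a-1/2)h<t}\phi'((a-1/2)h)\;.
$$
This function is constant on each interval $((a-1/2)h,(a+1/2)h)$. As $\phi'$ is odd and is positive on the negative axis, $\psi$ is non-negative and almost everywhere even, and $\psi(t)=O(e^{-t^2/4})$. Poisson summation, applied to the distributional derivative of $\psi$, shows that $\hat\psi(\theta)=\int\psi(t)e^{\mathrm i\theta t}dt$ satisfies
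$$
\theta\hat\psi(\theta)=\sum_{b\in\Z}(-1)^b\,(\theta+2\pi b/h)\,e^{-(\theta+2\pi b/h)^2/2}\;.
$$
The right-hand side is at most $2$ in absolute value. The terms with $b\ne0$ add up to an odd function, whose derivative on $[-\pi/h,\pi/h]$ is $O(e^{-1/h^2})$. In particular $\int\psi=1+O(e^{-1/h^2})$. After rescaling $\psi$ to a probability density we have
\begin{equation}\label{eq:fourier}
\hat\psi(\theta)=e^{-\theta^2/2}+O(e^{-1/h^2})\ \mbox{ for }|\theta|\le1/h,\qquad|\hat\psi(\theta)|\le3/|\theta|\ \mbox{ for all }\theta\neq 0\;.
\end{equation}

\smallskip\noindent\emph{Step 2: smoothing by a linear map.}
Apply Theorem \ref{thm:kashin} with $D=\ell$. The entries of $E\theta$ smaller than $c|\theta|/(4\sqrt\ell)$ in absolute value contribute at most $c\sqrt\ell|\theta|/2$ to $\|E\theta\|_1$. By Cauchy--Schwarz, there are at least $c^2\ell/4$ other entries. Repeat every row of $E$ a total of $\lceil4/c^2\rceil$ times and rescale. This gives vectors $f_1,\dots,f_R\in\R^\ell$, with $R=O(\ell)$ and $\sum f_af_a^T=I$, such that for every $\theta$ at least $\ell$ of them satisfy $|\ip{f_a}\theta|\ge|\theta|/\ell$.

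Let $\zeta_1,\dots,\zeta_R$ be independent with density $\psi$. The characteristic function of $\sum\zeta_af_a$ is $\prod_a\hat\psi(\ip{f_a}\theta)$. By (\ref{eq:fourier}), it equals $e^{-|\theta|^2/2}+O(\ell e^{-1/h^2})$ when $|\theta|\le1/h$. Elsewhere it is at most $(3\ell/|\theta|)^\ell$ in absolute value, and
$$
\int_{|\theta|>1/h}(3\ell/|\theta|)^{2\ell}\,d\theta\le(18\ell^2h)^\ell=(18\ell^{-8})^\ell\;.
$$
By Plancherel's theorem, the density of $\sum\zeta_af_a$ is within $\ell^{-3\ell}$ in $L^2$ of the standard Gaussian density. Both laws have mass $e^{-\Omega(\ell^2)}$ outside the ball of radius $\ell^2$, whose volume is at most $(2\ell^2)^\ell$. By Cauchy--Schwarz their total variation distance is at most $\ell^{-\ell}=r^{-\omega(1)}$.

Take $\lceil k/\ell\rceil$ independent copies and keep $k$ coordinates. We obtain a linear map $\Lambda:\R^{k'}\to\R^k$ of operator norm at most $1$, with $k\le k'=O(k)$, such that $\Lambda\zeta$ is within total variation distance $o(1)$ of a standard Gaussian. Each entry of $\zeta$ has the form $h(X+U-1/2)$, where $X$ is an integer and $U$ is an independent uniform point of $[0,1)$.

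\smallskip\noindent\emph{Step 3: sampling the integers.}
At a total error of $o(1)$ over all entries, we may assume that $|X|\le\ell^{11}$ and that all probabilities in the law of $X$ are multiples of $2^{-\ell^2}$. Then $X$ is determined by the position of a uniform $\ell^2$-bit number among at most $2\ell^{11}$ fixed breakpoints. The first $50\lambda$ bits of the number decide this position, except with probability at most $2\ell^{-39}$.

We sample in batches of $L=\ell^{100}$. A batch uses $50\lambda$ random bits for each sample, and a reserve of $\ell^{62}$ strings of $\ell^2$ random bits. A machine, given the breakpoints as a fixed additional input, sorts the prefixes together with their indices and merges them with the list of breakpoints. It completes each undecided sample with a fresh string from the reserve, locates it by scanning the breakpoints, and finally restores the original order. By Chernoff's inequality the reserve runs out with probability $e^{-\Omega(\ell^{61})}$, and in that case the machine outputs zeros.

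The sorting takes time $L\lambda^{O(1)}$, and the undecided samples take time $O(L)$. By Theorem \ref{thm:pf}, and since $L\le k'$, all $k'$ integers are produced from $O(\lambda k)$ random bits by a circuit of size $\lambda^{O(1)}k$, with error $o(1)$ in total variation.

\smallskip\noindent\emph{Step 4: the group.}
Let $N=\lceil r^2/s\rceil$. Let $\Omega$ have a factor $\Z_2$ for each random bit and a factor $\Z_N$ for each of the $k'$ variables $U$. Define $G(\omega)=\Lambda\zeta$, where the integers $X$ are the outputs of the circuit, and each $U$ is replaced by the corresponding residue divided by $N$. This rounding of $U$ moves $\Lambda\zeta$ by at most $\sqrt{k'}/N\le s$, which proves (1). Also $|G|\le(\ell+1)\sqrt{k'}\le r^2$.

For (2), each bit of $u+v$ needs $O(1)$ gates, and in a factor $\Z_N$ the residue of $u+v$ is $u+v-N\cdot\mathbf 1[u\ge N-v]$. The vector $G(u+v)$ is an affine function of these residues and of the output bits of the circuit. So its cost is $\lambda^{O(1)}k$, regardless of $s$, and the height is $O^*(1/s)$.
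\end{proof}

\begin{proof}[Proof of Claim \ref{clm:tubes}]
Let $k$ be a power of $2$ with $\ell^3\le k\le2\ell^3$. A \emph{random layer} is obtained by partitioning $[r]$ uniformly at random into sets of size $k$, and acting on each set by an independent Haar element of the orthogonal group. Let $S_0$ rotate each of $r/2$ coordinate planes by the angle $\arccos(1/r)$. Let $Q$ be a product of $\ell$ independent random layers, and put $S=QS_0Q^T$. We take $S_1,\dots,S_M$ to be independent copies of $S$. Properties (1) and (2) always hold, so it suffices to show that (\ref{eq:sep}) holds with probability $1-o(1)$ over all the choices.

\smallskip\noindent\emph{Step 1: a coupling.}
Let $u$ be a uniform unit vector, independent of $S$. Let $(u',v')$ be a uniformly random pair of unit vectors with inner product $1/r$. We show that $(u,Su)$ and $(u',v')$ can be coupled so that their expected squared distance is $r^{-\omega(1)}$.

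We view pairs of vectors as $r\times2$ matrices. The matrix $(u,Su)$ is the result of applying the $\ell$ layers to $A=(u_0,S_0u_0)$, where $u_0=Q^Tu$ is uniform and independent of the layers. Start a second matrix $A'$ with the law of $(u',v')$, and use the same partitions for both. For a part $Y$, let $A_Y,A'_Y$ be the corresponding $k\times2$ submatrices, and let $N_Y=A_Y^TA_Y$ and $N'_Y=A_Y'^TA'_Y$. When $A_Y$ is multiplied by a Haar matrix $L_Y$, multiply $A'_Y$ by $L_YO_Y$, where $O_Y$ is an orthogonal matrix minimizing $|A_Y-O_YA'_Y|$. Conditionally on the past, this is again a random layer. So the law of $A'$ does not change, and $A^TA=A'^TA'$ at all times.

Polar decomposition gives $|A_Y-O_YA'_Y|\le|Z|$, where $Z=N_Y^{1/2}-N_Y'^{1/2}$. Since $N_Y^{1/2}Z+ZN_Y'^{1/2}=N_Y-N'_Y$, we obtain
\begin{equation}\label{eq:polar}
|A_Y-O_YA'_Y|^2\le(4r/k)\,|N_Y-N'_Y|^2
\end{equation}
whenever both eigenvalues of $N'_Y$ are at least $k/(4r)$.

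Call a step \emph{bad} if this eigenvalue condition fails for some part, or if an entry of $A$ or $A'$ exceeds $\ell/\sqrt r$ in absolute value before the step. All four columns are uniform unit vectors, and $A'$ is rotation invariant and independent of the partition. By standard concentration on the sphere, a step is bad with probability at most $re^{-\Omega(k)}+4re^{-\Omega(\ell^2)}=r^{-\omega(1)}$.

Let $\rho_a,\rho'_a$ be the rows of $A,A'$, and put $D_a=\rho_a^T\rho_a-\rho_a'^T\rho'_a$. Then $\sum_aD_a=0$ and $N_Y-N'_Y=\sum_{a\in Y}D_a$. If all entries are at most $\ell/\sqrt r$, averaging over the partition gives
$$
\mathbb E\sum_Y|N_Y-N'_Y|^2\le\sum_a|D_a|^2\le\frac{8\ell^2}r\,|A-A'|^2\;.
$$
Together with (\ref{eq:polar}) and the bound $|A-A'|^2\le8$, this shows that each step multiplies $\mathbb E|A-A'|^2$ by at most $32\ell^2/k\le32/\ell$, up to an additive error $r^{-\omega(1)}$. After $\ell$ steps this expectation is $r^{-\omega(1)}$.

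\smallskip\noindent\emph{Step 2: a density bound.}
We measure densities with respect to Lebesgue measure, normalized so that $\ball$ has measure $1$. Let $x=Ru$ be uniform in $\ball$, with $R$ independent of the coupling, and let $\eta=r^{-10}$. Put $x^*=Ru'$. Let $y^*$ be the vector near $Rv'$, in the plane of $u'$ and $v'$, for which
$$
|y^*|=R+\eta\theta_1,\qquad\ip{u'}{y^*}/|y^*|=1/r+\eta\theta_2\;,
$$
where $\theta_1,\theta_2$ are independent and uniform in $[0,1]$. By Step 1, $(x^*,y^*)$ is within $O(\eta)$ of $(x,Sx)$ with probability $1-o(1)$.

Given $x^*$, the law of $y^*$ is invariant under the rotations that fix $x^*$. Under the reference measure, the norm has density $r|y^*|^{r-1}$, and the normalized inner product with $u'$ has density at least $1$ near $1/r$. The event $R^r\ge1/r$ has probability $1-o(1)$, and on it $r|y^*|^{r-1}\ge1$. Conditioned on this event, $(x^*,y^*)$ therefore has density at most $2\eta^{-2}$.

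Put $\tau_+=(1+1/r)\tau$, and let $t_0$ and $t_+$ be independent uniform points of $r^{-6}\ball$ and $\tau_+\ball$. Shifting the uniform law on $\sigma\ball$ by a vector $w$ changes it by $O(r|w|/\sigma)$ in total variation. Hence consecutive pairs in the list
$$
(x,\,Sx+t_+),\quad(x+t_0,\,S(x+t_0)+t_+),\quad(x+t_0,\,Sx+t_+),\quad(x^*+t_0,\,y^*+t_+)
$$
have laws at distance $o(1)$. Adding independent noise does not increase the maximum of a density. So the law of $(x,Sx+t_+)$ is within $o(1)$ of a law with density at most $2r^{20}$. It follows that the set where its own density exceeds $4r^{20}$ has probability $o(1)$.

\smallskip\noindent\emph{Step 3: separation.}
For $x\in\ball$, the density just considered is $q(x,y)/\tau_+^r$, where $q(x,y)=\mathbb P_S(|y-Sx|\le\tau_+)$. As $\tau_+^r\le3\tau^r$, we get $q(x,Sx+t_+)\le12r^{20}\tau^r$ with probability $1-o(1)$. Replacing $t_+$ by a uniform $t\in\tau\ball$ multiplies the failure probability by at most $3$. When this bound holds at $(x,S_\mu x+t)$, the expected number of indices $\mu'\ne\mu$ violating (\ref{eq:sep}) is at most $12Mr^{20}\tau^r=o(1)$.
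\end{proof}

\section{Proofs of Lemmas \ref{lem:convert} and \ref{lem:ball}}\label{sec:first}

\begin{proof}[Proof of Lemma \ref{lem:convert}]
Write $\alpha=a_{i+1}$ and $\beta=a_{i+2}$. By (\ref{eq:sum}) we have $\Delta\alpha+\Delta\beta=\Delta\gamma$, and the entries of this vector lie in $\{-1,0,1\}$. Two integers whose sum lies in $\{-1,0,1\}$ have a non-positive product. On the other hand, the test $\ip\alpha\beta$ shows that the integer $\sum_h\Delta\alpha_h\Delta\beta_h$ is zero. So every product vanishes, which proves (1). In particular, at the coordinate of a gate $g_h$,
\begin{equation}\label{eq:either}
(\Delta\alpha_h,\Delta\beta_h)\in\{(\Delta g_h,0),\ (0,\Delta g_h)\}\;.
\end{equation}

We prove (2) when $u$ is left; the other case follows by exchanging $\alpha$ and $\beta$. It is clear that $\tilde F$ is left. Since $\Delta F_2(v)=0$, it is enough to show that $\Delta\beta_h=0$ for every gate of the task.

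If $g_h$ is the comparison $\mathbf 1[a(u)\ge b(v)]$, put $U_h=a(u)$. If $g_h$ is the NAND of $g_{h'}$ and $g_{h''}$, put $U_h=-\alpha_{h'}-\alpha_{h''}$. The functions $U_h$ are left and integer-valued, so the test $\sum_hU_h\beta_h$ gives
\begin{equation}\label{eq:gates}
\sum_h\Delta U_h\,\Delta\beta_h=0\;.
\end{equation}

Consider a gate with $\Delta\beta_h\ne0$. By (\ref{eq:either}), $\Delta\beta_h=\Delta g_h$. Exchanging $e$ and $e'$ does not change the product $\Delta U_h\Delta\beta_h$, so in finding its sign we may assume that $g_h(e)=1$ and $g_h(e')=0$. If $g_h$ is a comparison, then $\Delta U_h>0$, because $e$ and $e'$ have the same threshold $b(v)$. If $g_h$ is a NAND gate, then both of its inputs equal $1$ on $e'$, and at least one equals $0$ on $e$. So $\Delta g_{h'}$ and $\Delta g_{h''}$ are non-positive, and not both zero. By (\ref{eq:either}) we get $\Delta U_h\ge0$, with strict inequality if $\Delta\beta_{h'}=\Delta\beta_{h''}=0$.

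Thus all terms of (\ref{eq:gates}) are non-negative, and the first gate with $\Delta\beta_h\ne0$ would contribute a positive term. Hence there is no such gate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ball}]
In a ball carrier, denote the points of an edge by $(\mu,t),x,y$ as in Subsection \ref{subsec:carriers}. By Fact \ref{fact:anchor} and (\ref{eq:sep}), every edge satisfies
\begin{equation}\label{eq:ballrel}
y=S_\mu x+t+O^*(\delta),\qquad|y-S_{\mu'}x|\ge(1+1/r)\tau-O^*(\delta)\ \mbox{ for }\mu'\ne\mu\;.
\end{equation}
Since $|t|\le\tau$, it follows that \emph{two edges whose pairs $(x,y)$ differ by $O^*(s)$ have the same patch}.

In $\cS_i$ the edges $e$ and $e'$ share $(\mu,t)$, so $\Delta y=S_\mu\Delta x+O^*(\delta)$. By Claim \ref{clm:tubes}(1),
$$
\ip{\Delta x}{\Delta y}=|\Delta x|^2/r+O^*(\delta)\,|\Delta x|\;.
$$
The test $\ip xy$ bounds the left-hand side by $2\delta^2$. So $\Delta x=O^*(\delta)$, and then $\Delta y=O^*(\delta)$. The pairs $(x,y)$ of all four edges are thus within $O^*(\delta)$ of each other, and $\cS_i$ is locked.

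Now suppose that $\cR_J$ is locked, and let $i'\ne i$. In $\cS_{i'}$, one of the points $x,y$ lies in part $i$, and is common to $e$ and $e'$. Let $w$ denote the other one, and let $F=w+O^*(s)$ be the ball task. Its input $v$ is common to $e$ and $e'$. Of its input $u$ and the point $w$, one is left and the other is right. By Lemma \ref{lem:convert}(2) and the test $\ip{\tilde F}{w}$,
$$
2\delta^2\ge\ip{\Delta F}{\Delta w}=|\Delta w|^2+O^*(s)\,|\Delta w|\;.
$$
Hence $\Delta w=O^*(s)$, so $e$ and $e'$ have the same patch $\mu$. The patch of an edge is determined by its vertex in part $i'$, and each of $p,p'$ shares that vertex with $e$ or $e'$. Therefore $\cS_{i'}$ is locked.
\end{proof}

\section{Proof of Lemma \ref{lem:rot}}\label{sec:second}

We use the notation of Subsection \ref{subsec:fibres} for the carrier $\cR_j$ and the fibre $(i,j)$. The relation $w_1w_2w_3=I$ is invariant under cyclic shifts, so by Fact \ref{fact:anchor} every edge satisfies
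\begin{equation}\label{eq:rel}
y^T=zx+O^*(\delta)\;.
\end{equation}
The edges $e$ and $e'$ have the same $z$, $\tilde z$ and $v$. We first show that $e$ and $e'$ are close on the scale $\kappa$, and then that they are close on the scale $\delta$.

\begin{claim}\label{clm:coarse}
We have $\Delta\bar x=\Delta\bar y=0$.
\end{claim}

\begin{proof}
Let $F=G_j(u+v)$ be the Gaussian task, and put $F'=G_j(w)$. The function $F'$ is right. By the assumption of the lemma and Lemma \ref{lem:convert}(2), the function $\tilde F$ is left and $\Delta\tilde F=\Delta F$. From (\ref{eq:rel}) and (\ref{eq:adm}) we have
\begin{equation}\label{eq:deltas}
\Delta y_k=\tilde z\,\Delta x_k+O^*(s),\qquad\Delta F'=\tilde z^T\Delta F+\Delta P+O(s)\;.
\end{equation}
For each $1\le k\le B$ we use the test $\ip{x_k}{F'}-\ip{\tilde F}{y_k}$. It is the inner product of the left function $(x_k,-\tilde F)$ and the right function $(F',y_k)$. When we substitute (\ref{eq:deltas}) into $\ip{\Delta x_k}{\Delta F'}-\ip{\Delta F}{\Delta y_k}$, the terms $\ip{\Delta x_k}{\tilde z^T\Delta F}$ and $\ip{\Delta F}{\tilde z\Delta x_k}$ cancel. Since $|F|\le r^2$, Fact \ref{fact:test} gives
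\begin{equation}\label{eq:round}
\ip{\Delta x_k}{\Delta P}=O^*(s)\;.
\end{equation}

Suppose the claim fails, and let $k$ be the least index with $(\Delta\bar x_k,\Delta\bar y_k)\ne0$. By (\ref{eq:P}) and (\ref{eq:deltas}),
$$
\ip{\Delta x_k}{\Delta P}=\ve^k\Big(\ip{\Delta x_k}{\Delta\bar x_k}+\ip{\Delta y_k}{\Delta\bar y_k}+O(\ve r^2)\Big)+O^*(s)\;.
$$
Rounding to the centre of a cube is monotone in each entry, so every entry contributes a non-negative amount to the two inner products in parentheses. In some entry the centres differ, and so they differ by at least $\kappa$. The unrounded values then lie on opposite sides of a wall. By Fact \ref{fact:anchor}, each is at distance at least $r^{-5}\kappa/2$ from that wall. This entry contributes at least $r^{-5}\kappa^2=r^{-25}$. As $\ve r^2=r^{-98}$, we conclude that
$$
\ip{\Delta x_k}{\Delta P}\ge\tfrac12r^{-25}\ve^B-O^*(s)\;.
$$
This contradicts (\ref{eq:round}), because $s=\ve^{2B}$.
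\end{proof}

\begin{claim}\label{clm:fine}
We have $\Delta x=O^*(\delta)$ and $\Delta y=O^*(\delta)$.
\end{claim}

\begin{proof}
We use the test $\ip{\bar x^Tx}{\bar y\,y^T}$, whose first factor is left and whose second factor is right. By Claim \ref{clm:coarse} and (\ref{eq:rel}),
$$
\Delta(\bar x^Tx)=\bar x^T\Delta x,\qquad\Delta(\bar y\,y^T)=\bar yz\,\Delta x+O^*(\delta)\;.
$$
Relation (\ref{eq:rel}) also gives $yz=x^T+O^*(\delta)$. So both $\bar x^T$ and $\bar yz$ are within $O(\kappa r)=o(1)$ of the orthogonal matrix $x(e)^T$. Fact \ref{fact:test} now yields
$$
2\delta^2\ge\tfrac12|\Delta x|^2-O^*(\delta)\,|\Delta x|\;.
$$
Hence $\Delta x=O^*(\delta)$, and $\Delta y=O^*(\delta)$ follows from (\ref{eq:rel}).
\end{proof}

By Claim \ref{clm:fine}, the points $x$ and $y$ of all four edges are within $O^*(\delta)$ of those of $e$. Each edge satisfies $z=y^Tx^T+O^*(\delta)$, so the same is true of the points $z$. Thus all four triples are within $O^*(\delta)$ of the anchor of $e$, and by Fact \ref{fact:anchor} they have the same labels. A patch of $\cR_j$ is a triple of labels, so $\cR_j$ is locked. This proves Lemma \ref{lem:rot}. \qed

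\end{document}
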